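# Zeros of linear combinations of L-functions, on and off the critical line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that at least 67.25% of the zeros of a linear combination of Dirichlet L-functions with a common functional equation are simple and lie on the critical line, however many terms it has. We also prove that $\gg T\log T/\sqrt{\log\log T}$ zeros lie off the line, which is the lower bound conjectured by Bombieri and Hejhal, and we prove Hejhal's conjecture on their horizontal distribution. The last two results also cover Epstein zeta functions. In the random matrix model of Barhoumi, Hughes, Najnudel and Nikeghbali, we find the exact asymptotic number of exceptional zeros.

## 1. Results

Let $F=\sum_{j=1}^J b_jL_j$ be a linear combination of $J\ge2$ L-functions, with $b_j\in\mathbb C\setminus\{0\}$. Suppose that the terms share a functional equation. Bombieri and Hejhal [BH] proved that almost all zeros of $F$ lie on the critical line, assuming GRH and a zero-spacing hypothesis. They conjectured that the number of exceptions up to height $T$ has order $T\log T/\sqrt{\log\log T}$. The paper [BHNN] proves the random matrix analogue of their theorem. We ask what can be proved without hypotheses, and how many exceptions there are.

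### Zeros on the line

**Theorem 1.** *Let $\chi_1,\dots,\chi_J$ be distinct primitive characters of the same conductor and parity. Suppose that $b_j$ times the completed L-function of $\chi_j$ is real on the critical line. Then, as $T\to\infty$, a proportion at least*
$$\tfrac32-\tfrac1{\sqrt2}\cot\tfrac1{\sqrt2}-o(1)=0.6725\ldots-o(1)$$
*of the zeros of $F=\sum b_jL(s,\chi_j)$ with ordinate in $(T,2T]$ are simple and on the critical line.*

For $J=2$, the best previous proportion on the line was 31%, due to Lamzouri [La2]. Under GRH, [BH] gives 34.5%. For general $J$, Selberg obtained a positive proportion, and Dousselin [D] obtained $2.16\cdot10^{-6}/(J\log J)$ for large $J$. Our constant is the one obtained by Alpöge and Furman [AF] for $\zeta$ itself.

### Zeros off the line

Here no common functional equation is needed. Let each $L_j$ be a finite product of L-functions of primitive Dirichlet characters and holomorphic newforms, normalised to have critical line $\Re s=\frac12$. We assume that no two $L_j$ share a factor. The last one, $L_J$, may be the empty product $1$.

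Write $\log L_j(s)=\sum_{p,k}a_j(p^k)/(kp^{ks})$, where $a_j(p^k)\ll1$. Rankin–Selberg theory gives
$$\sum_{p\le x}\frac{a_i(p)\overline{a_j(p)}}p=\mathbf 1_{i=j}\,\xi_j\log\log x+c_{ij}+o(1),\tag{1}$$
with $\xi_j>0$ unless $L_j=1$. By [S, F, BLTZ], the nontrivial zeros $\rho=\beta+i\gamma$ of $L_j$ satisfy, for some $\kappa\in(0,1]$,
$$\#\{\rho:|\beta-\tfrac12|\ge\sigma,\ |\gamma|\le T\}\ll T^{1-\kappa\sigma}\log T\qquad(\sigma\ge0).\tag{2}$$

This setting includes the Davenport–Heilbronn function and $\zeta(s)-a$ for $a\ne0$. It also includes the Epstein zeta function of every positive definite integral binary form of fundamental discriminant and class number greater than one.

Let $N_F(\sigma,T)$ count the zeros of $F$ with $\beta>\sigma$ and $T<\gamma\le2T$. Let $U_j$ be independent centred Gaussians of variance $\xi_j/2$, and put
$$c_F=\frac1{4\pi}\,\mathbb E\max_jU_j>0.$$
For $J=2$, this is $\sqrt{\xi_1+\xi_2}/(8\pi^{3/2})$.

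**Theorem 2.** *For every $\varepsilon>0$, every $A\ge A_0(F,\varepsilon)$ and every $T\ge T_0(F,\varepsilon,A)$,*
$$N_F\Big(\frac12+\frac A{\log T},T\Big)\ge\frac{c_F-\varepsilon}{A}\,\frac{T\log T}{\sqrt{\log\log T}}.$$

**Theorem 3.** *There is $c>0$ such that, whenever $\delta\to0$ and $\delta\log T\to\infty$,*
$$N_F(\tfrac12+\delta,T)=(c_F+o(1))\frac{T}{\delta\sqrt{\log(1/\delta)}}+O(T^{1-c\delta}\log T).$$
*If the $L_j$ satisfy GRH, the last term can be omitted. Under GRH we also have $N_F(\frac12+\frac a{\log T},T)\asymp_a T\log T/\sqrt{\log\log T}$ for every fixed $a>0$.*

Thus the asymptotic formula holds unconditionally when $G=1/\delta\to\infty$ and $G\le c'\log T/\log\log\log T$.

Hejhal [He] conjectured it for $J=2$ in the range $(\log T)^\eta\le G\le\log T/(\log\log T)^{1+\eta}$. He proved the order of magnitude there for almost all coefficients. Lamzouri and Lee [LL] proved the formula for $\log\log T\le G\le(\log T)^\nu$, with a small $\nu\asymp1/J$. For a given $F$, their result produces fewer than $T(\log T)^\nu$ zeros off the line. For $\zeta(s)-a$, Ha and Lee [HL] reached $\nu<1/13$.

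### Random matrices

**Theorem 4.** *Let $\mathcal U_1,\dots,\mathcal U_J$ be independent Haar matrices in $SU(N)$, and let $b_j$ be fixed nonzero reals. Let $N_{\rm on}$ be the number of zeros of $\sum b_j\det(I-z\mathcal U_j)$ on the unit circle. Then*
$$N-\mathbb EN_{\rm on}\sim\sqrt2\,(1-\gamma_E)\,m_J\,\frac N{\sqrt{\log N}},$$
*where $\gamma_E$ is Euler's constant and $m_J$ is the expected maximum of $J$ independent standard Gaussians.*

The bound in [BHNN] was $O(N(\log N)^{-1/22})$. For L-functions, the upper bound in the Bombieri–Hejhal conjecture remains open.

### Method

At most heights one term of $F$ dominates. This is the carrier wave of [BH]. Theorem 1 follows by applying the inequality of [AF, La1] locally, once we know that the choice of carrier does not bias pair correlation.

The zeros counted in Theorems 2–4 come from rare ties between two terms. Section 4 constructs a sieve that resolves these ties. Section 6 controls the small values of $F$ by passing through successively larger scales. This removes the need to average over the coefficients.

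## 2. Local structure

Constants $c,C$ and implied constants may depend on $F$. The $L_j$ are Euler products differing pairwise at infinitely many primes, so they are linearly independent. Fix $\Delta\ge2$ such that the first nonzero term of the Dirichlet series $F$ is more than twice as large as the rest on $\Re s\ge\frac12+\frac\Delta2$. By Jensen's formula, $F$ has $O(\log T)$ zeros with $\beta\ge\frac12$ and $|\gamma-T|\le1$.

The symbols $\mathbb P_T,\mathbb E_T$ refer to $t$ uniform in $[T,2T]$. The symbols $\mathbb E$ and $\|\cdot\|_q$ refer to independent variables $X_p$ uniform on the unit circle, extended completely multiplicatively to $X_n$. A function of the $X_p$ becomes a function of $t$ on setting $X_p=p^{-it}$.

A *polynomial of length $N$* is a linear combination of the $X_m\overline{X_n}$ with $m,n\le N$. Its Fourier coefficients are bounded by its $L^1$ norm. Termwise integration therefore gives
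$$\mathbb E_Tf=\mathbb Ef+O(T^{-1/2}\|f\|_1)\qquad\text{for }f\text{ of length}\le T^{1/6}.\tag{3}$$

For $0<\delta\le2\Delta$, put
$$A=\delta\log T,\qquad V=\max(1,\log(1/\delta)),\qquad y=e^{B/\delta},\qquad \ell_j(w)=L_j(\tfrac12+it+\delta w).$$
We always assume that $A$ exceeds a large constant. We take $B=\sqrt A$, except in Section 7, where $B=\sqrt{\log A}$. Sections 4 and 5 are valid for both choices.

Let $v(n)=\min(1,2\log^+(y/n)/\log y)$. Split the primes up to $y$ into blocks $I_\nu=\{p:e^{-\nu-1}<\log p/\log y\le e^{-\nu}\}$, for $\nu\ge0$. Define
$$P_{j,\nu}(w)=\sum_{p\in I_\nu}\sum_{k\le\nu+2}\frac{a_j(p^k)v(p^k)X_p^k}{k\,p^{k(1/2+\delta w)}},\qquad P_j=\sum_\nu P_{j,\nu}.$$
Call $p$ *small* if $\log p\le\delta^{-1/2}$. If $I_\nu$ contains a small prime, then $V\le2(\nu+1)$. Hence the omitted terms with $k>\nu+2$ total $O(\delta^{1/6})$ for $\Re w\ge0$.

Let $\mathcal K=[\frac12,3]+i[-1,2]$, let $\mathcal K'$ be its $\frac14$-neighbourhood, and put
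$$Y=1+\max_j\sup_{\mathcal K}|P_j'|.$$
Hoeffding's inequality gives $\|P_{j,\nu}(w)\|_q+\|P_j'(w)\|_q\ll\sqrt q$ on $\mathcal K'$. For analytic $f$ we have $\sup_{\mathcal K}|f|^q\ll\int_{\mathcal K'}|f|^q$. In particular, $\mathbb E_TY^2\ll1$.

**Lemma 5.** *There is a set $\mathcal B_\delta$ with $\mathbb P_T(\mathcal B_\delta)\ll e^{-cA}$, empty under GRH, outside which the following hold.*

*(a) On $\mathcal K$, we have $\ell_j=\exp\big(P_j+O((e^{-c\sqrt A}+\delta^{1/6})Y)\big)$.*

*(b) In $|w|\le10$, the function $\ell_j$ has $O(A+Y)$ zeros, and $\log|\ell_j(w)|\le\Re P_j(1)+C(A+Y)$. If $w$ is also at distance at least $\epsilon\in(0,1]$ from all zeros, then*
$$\log|\ell_j(w)|\ge\Re P_j(1)-C(A+Y)\log(2/\epsilon).$$

*Proof.* We follow Selberg [S]. Put $w_\rho=(\rho-\frac12-it)/\delta$, and call $\rho$ exceptional if $\Re w_\rho>\frac14$. Let
$$E(t)=\sum_j\sum_{\rho\text{ exceptional}}\frac{e^{B\Re w_\rho}}{1+(\Im w_\rho)^2}.$$
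Since $y\le T^{\kappa/2}$, (2) gives $\mathbb E_TE\ll Ae^{-\kappa A/8}+T^{-1/2}\ll e^{-cA}$. Take $\mathcal B_\delta=\{E>1/101\}$. Outside this set, exceptional zeros have $|\Im w_\rho|\ge10$.

Drop the index $j$, and let $\tilde P$ be $P$ with the omitted terms restored. Selberg's identity reads
$$\frac{\ell'}\ell(w)=\tilde P'(w)+\frac2B\sum_\rho\frac{e^{B(w_\rho-w)/2}-e^{B(w_\rho-w)}}{(w-w_\rho)^2}+O(T^{-1}e^{-B\Re w/2}),$$
where the error accounts for the pole and the trivial zeros. Put $Z=\sum_\rho|1-w_\rho|^{-2}$. Treating the two kinds of zeros separately gives
$$\frac{\ell'}\ell(w)=\tilde P'(w)+O\big(e^{-B\Re w/4}(Z+1)\big)\qquad(w\in\mathcal K+[0,\infty)).\tag{4}$$

Hadamard's formula gives $\Re\frac{\ell'}\ell(1)=\sum_\rho\Re\frac1{1-w_\rho}+O(A)$. A nonexceptional zero contributes at least $\frac34|1-w_\rho|^{-2}$. The exceptional zeros contribute $O(1)$, both to this sum and to $Z$. Hence $Z\ll A+Y+e^{-B/4}Z$, so $Z\ll A+Y$. Integrating (4) horizontally from $+\infty$ proves (a).

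For (b), the bound on $Z$ bounds the number of zeros. With $\tau_\rho=(w-1)/(1-w_\rho)$, the Hadamard product gives
$$\log|\ell(w)/\ell(1)|=\sum_\rho\big(\log|1+\tau_\rho|-\Re\tau_\rho\big)+O(A+Y).$$
Each summand is at most $|\tau_\rho|^2/2$. It is at least $-C|\tau_\rho|^2\log(2/\epsilon)$ when $|w-w_\rho|\ge\epsilon$. ∎

## 3. Proof of Theorem 1

Write $e(x)=e^{2\pi ix}$. Fix $\eta>0$ and a bounded probability density $\varrho$ on $[-\frac12+\eta,\frac12-\eta]$. Put
$$r(\alpha)=\int\varrho(u)\varrho(u+\alpha)\,du,\qquad\|S\|_r^2=\int|S|^2r,\qquad C(\varrho)=r(0)+\int|\alpha|r(\alpha)\,d\alpha.$$
For a finite multiset $Z\subset\mathbb C$, let $S_Z(\alpha)=\sum_{z\in Z}e(\alpha z)$. The next inequality comes from [AF], in the form given by Lamzouri [La1].

**Lemma 6.** *If $Z$ is invariant under conjugation and has $n_1$ simple real elements, then $n_1\ge2|Z|-\|S_Z\|_r^2$.*

*Proof.* The Hermitian operator $H$ with kernel $\sqrt{\varrho(u)\varrho(v)}\,S_Z(u-v)$ has trace $|Z|$ and Hilbert–Schmidt norm $\|S_Z\|_r$. A real point contributes a positive operator of rank one. A conjugate pair contributes a difference of two such operators.

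Thus $H=H_1+H_+-H_-$, with all three operators positive. Here $H_1$ has trace $n_1$ and rank at most $n_1$, and $H_+$ has rank at most $(|Z|-n_1)/2$. Let $\Pi$ be the sum of the orthogonal projections onto the ranges of $H_+$ and $H_++H_1$. Then $\operatorname{tr}H\Pi\ge2|Z|-n_1$ and $\operatorname{tr}\Pi^2\le2|Z|-n_1$. Now expand $\operatorname{tr}(H-\Pi)^2\ge0$. ∎

Put $\mathcal L=\log T$ and $z_\rho=\mathcal L(\rho-\frac12-it)/(2\pi i)$. Let $Z_j$ and $Z_F$ be the multisets of rescaled zeros of $L_j$ and $F$ in the window $|\Re z|<M/2$, $|\Im z|<M$. The functional equation makes $Z_F$ invariant under conjugation.

We let $T\to\infty$ and then $M\to\infty$. A property holds *typically* if its probability tends to $1$ in this limit. By (2), typically no $L_j$ has a zero with $|\Re z|\le M$ and $|\Im z|\ge M/2$.

Let $x=T^{1/\log\log T}$ and
$$G_j=(\log\log T)^{-1/2}\,\Re\sum_{p\le x}\chi_j(p)X_p/\sqrt p.$$
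By (1) and (3), the mixed moments of the $G_j$ converge to those of independent Gaussians of variance $\frac12$. Let $j^*=j^*(t)$ maximise $G_j$.

**Step 1: the zeros of $F$ follow the carrier.** Apply Lemma 5 with $A=8M$, so that the window lies in $|w|\le1$. Typically $t\notin\mathcal B_\delta$ and $Y\le M$. The difference $\Re P_j(1)-G_j\sqrt{\log\log T}$ has mean square $O(\log\log\log T)$. So typically $\Re P_{j^*}(1)$ exceeds all the other $\Re P_j(1)$ by $(\log\log T)^{1/4}$.

Remove discs of radius $\epsilon=e^{-10M}$ about the zeros of $\ell_{j^*}$. On the rest of $|w|\le2$, Lemma 5(b) shows that $b_{j^*}\ell_{j^*}$ dominates the sum of the other terms. The components of the removed set that meet the window have diameter $O(M\epsilon)$. Typically none meets its boundary: the horizontal sides were excluded above, and the vertical sides are met with probability $O(M^2\epsilon)$.

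Rouché's theorem on each component gives, typically,
$$|Z_F|=|Z_{j^*}|,\qquad\sup_{|\alpha|\le1}|S_{Z_F}-S_{Z_{j^*}}|\le1.\tag{5}$$

**Step 2: smoothing the window.** Fix $\psi$ with $\hat\psi\in C_c^\infty(-\eta,\eta)$ even and $0\le\hat\psi\le\hat\psi(0)=1$. Let $\phi=\mathbf 1_{[-M/2,M/2]}*\psi$, and put
$$S_j(\alpha)=\sum_\rho\phi(z_\rho)e(\alpha z_\rho),$$
summed over all nontrivial zeros of $L_j$. The integral of $\psi$ along every horizontal line is $1$, and $\psi(z)\ll_ke^{2\pi|\Im z|}(1+|\Re z|)^{-k}$. Hence, typically,
$$\sup_{|\alpha|\le1}|S_j-S_{Z_j}|\ll_k\Xi:=\sum_\rho T^{2|\beta-1/2|}\big(1+\big||\Re z_\rho|-M/2\big|\big)^{-k}.$$
Take $q=\kappa/4$ and $k\ge10/q$. Subadditivity of $u\mapsto u^q$ and (2) give
$$\mathbb E_T\Xi^q\ll1+\frac1{T\mathcal L}\sum_{|\gamma|\le3T}T^{\kappa|\beta-1/2|/2}\ll1,$$
with a constant independent of $M$. Together with (5), this shows that typically
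$$\sup_{|\alpha|\le1}|S_{Z_F}-S_{j^*}|\le M^{1/4}.\tag{6}$$

**Step 3: the carrier does not bias the mean square.** For fixed $M$, uniformly in $|\alpha|\le1-2\eta$, the explicit formula gives
$$S_j(\alpha)=\hat\phi(\alpha)-\frac1{\mathcal L}\sum_n\frac{\Lambda(n)}{\sqrt n}\Big[\chi_j(n)X_n\,\hat\phi\Big(\frac{\log n}{\mathcal L}-\alpha\Big)+\overline{\chi_j(n)X_n}\,\hat\phi\Big(\frac{\log n}{\mathcal L}+\alpha\Big)\Big]+o(1).$$
Only $n\le T^{1-\eta}$ occur. Primes up to $x$ and higher prime powers contribute $o(1)$ in mean square. Let $\mathcal D_j(\alpha)$ be the contribution of the primes greater than $x$. By the prime number theorem,
$$\mathbb E|\mathcal D_j(\alpha)|^2\to\sigma_M(\alpha):=\int|u|\,\hat\phi(u-\alpha)^2du\le M|\alpha|+O(\log M).$$

Let $W$ be a fixed polynomial in $G_1,\dots,G_J$. The distinct frequencies in $W\mathcal D_j$ and $\mathcal D_j$ are separated by at least $T^{-1+\eta-o(1)}$. Moreover, $W$ and $\mathcal D_j$ involve disjoint sets of primes. The Montgomery–Vaughan mean value theorem therefore gives
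$$\mathbb E_T[W|\mathcal D_j|^2]=\mathbb EW\cdot\mathbb E|\mathcal D_j|^2+o(1).$$
By the method of moments, $(G_1,\dots,G_J)$ has the same Gaussian limit under the normalised weight $|\mathcal D_j|^2$. (A similar twisting of the explicit formula is used in [RS2].) Hence
$$\mathbb E_T[|\mathcal D_j(\alpha)|^2;\,j^*=j]\to\sigma_M(\alpha)/J.$$
Summing over $j$, we obtain, boundedly in $\alpha$,
$$\mathbb E_T|S_{j^*}(\alpha)-\hat\phi(\alpha)|^2\to\sigma_M(\alpha).\tag{7}$$

**Step 4: counting.** At $\alpha=0$, (6) and (7) show that typically $|Z_F|=M+O(M^{1/4})$. We have $r\le r(0)$, $\int\hat\phi^2\le M$ and $\int|\hat\phi|\ll\log M$. So (7) also gives
$$\limsup_{T\to\infty}\mathbb E_T\|S_{j^*}\|_r^2\le\int(|\hat\phi|+\sqrt{\sigma_M})^2r\le M\,C(\varrho)+O(\sqrt M\log M).$$
Apply Lemma 6 to $Z_F$ for typical $t$, and use $n_1\ge0$ for the other $t$. By (6), we get $\mathbb E_Tn_1\ge(2-C(\varrho)-o(1))M$.

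Each simple critical zero is counted for a set of $t$ of measure at most $2\pi M/\mathcal L$. The total number of zeros of $F$ with ordinate in $(T,2T]$ is asymptotic to $T\mathcal L/2\pi$ (see [D, §2]). The proportion is therefore at least $2-C(\varrho)-o(1)$.

Finally, make the Montgomery–Taylor choice $\varrho(u)\propto\cos(\sqrt2u)$ and let $\eta\to0$. For the limiting density, $\varrho(u)+\int|u-v|\varrho(v)dv$ is constant on $[-\frac12,\frac12]$. Evaluating it at $u=\frac12$ gives $C(\varrho)=\frac12+\frac1{\sqrt2}\cot\frac1{\sqrt2}$. ∎

## 4. A sieve for ties

Fix $i\ne j$. Put $u=\Re(P_i(1)-P_j(1))$ and $\omega(x)=(1+x^2)^{-1}$. Define
$$\|W\|_q^*=\inf_{W'}\big(\|W'\|_q+V\|W-W'\|_q\big),$$
where $W'$ ranges over functions that do not involve the small primes. This norm has three properties.

* By Hölder's inequality, $\|W_1W_2\|_q^*\le\|W_1\|_{2q}^*\|W_2\|_{2q}^*$.
* If $W$ involves only the blocks $I_0,\dots,I_\nu$, then $\|W\|_q^*\le2(\nu+1)\|W\|_q$.
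* On $\mathcal K'$ we have $\|P_j'(w)\|_q^*\ll_q1$, since the small primes contribute $O_q(\sqrt\delta)$ in $L^q$.

By (1), the small primes contribute variance $\frac14(\xi_i+\xi_j)V+O(1)$ to $u$. By the Berry–Esseen theorem, their contribution lies in any given unit interval with probability $O(V^{-1/2})$. Hence, uniformly in $x\in\mathbb R$,
$$\mathbb E[|W|\,\omega(u-x)]\ll V^{-1/2}\|W\|_1^*.\tag{8}$$

Fix distinct points $w_1=1,w_2,\dots,w_m\in\mathcal K$. Regard
$$\mathbf P=(P_h(w_k)-P_J(w_k))_{h<J,\,k\le m}$$
as a real vector, with block decomposition $\sum_\nu\mathbf P_\nu$. Then $u$ is a linear form in $\mathbf P$. Write $\omega_x(\mathbf p)=\omega(u(\mathbf p)-x)$. For $\Lambda\ge1$, define
$$\|\Phi\|_{(\Lambda)}=\sup\frac{|\partial_{e_1}\cdots\partial_{e_k}\Phi(\mathbf p)|}{\Lambda^k\omega_x(\mathbf p)},$$
where the supremum is over $k\ge0$, unit vectors $e_1,\dots,e_k$, and $\mathbf p$.

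Let $\psi$ now be an even Schwartz probability density on this space, with $\int\psi(\mathbf p)e^{i\zeta\cdot\mathbf p}d\mathbf p$ supported in $|\zeta|\le\frac12$. Its derivatives decay rapidly, uniformly in their order. Put $\psi_\Lambda(\mathbf p)=\Lambda^{\dim}\psi(\Lambda\mathbf p)$. Then
$$|f|\le\omega_x\quad\Longrightarrow\quad\|f*\psi_\Lambda\|_{(\Lambda)}\ll1.\tag{9}$$
In particular, for suitable $C$, the function $\bar\omega=C\omega_x*\psi$ satisfies $\bar\omega\ge\omega_x$ and $\|\bar\omega\|_{(\Lambda)}\ll1$.

**Proposition 7.** *Let $1\le\Lambda\le A^{1/10}$, with $A$ large in terms of $m$. The following hold uniformly in $x$.*

*(a) We have $|\mathbb E_T\Phi(\mathbf P)-\mathbb E\Phi(\mathbf P)|\ll e^{-A^{1/4}}V^{-1/2}\|\Phi\|_{(\Lambda)}$.*

*(b) There is a polynomial $\Omega\ge\omega(u-x)$, of length $T^{O(A^{-1/4})}$ and involving only primes up to $y$, such that $\|\Omega\|_2\ll1$ and $\mathbb E[|W|\Omega]\ll V^{-1/2}\|W\|_2^*$ for all $W$.*

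The errors carry the factor $V^{-1/2}$ even when $A$ is bounded. The proof combines blockwise truncation, as in Brun's sieve and [Hp], with Taylor expansion of smoothed test functions, as in [KNW].

*Proof.* Put $K=2\lceil A^{1/4}\rceil$ and $K_\nu=K+2\nu$. Define
$$\mathcal T_\nu=\sum_{k<K_\nu}\frac{(\mathbf P_\nu\cdot\nabla)^k}{k!},\qquad\tau_\nu=C(1+|\mathbf P_\nu|^2),\qquad r_\nu=\tau_\nu\frac{(\Lambda|\mathbf P_\nu|)^{K_\nu}}{K_\nu!}.$$
In the norm $\|\cdot\|_{(\Lambda)}$, translation by $\mathbf P_\nu$ has operator norm at most $\tau_\nu$. By Taylor's formula, it differs from $\mathcal T_\nu$ by an operator of norm at most $r_\nu$.

Let $\mathbf S_\nu=\sum_{a\ge\nu}\mathbf P_a$ and $\Phi_\nu=(\prod_{a\ge\nu}\mathcal T_a\,\Phi)(0)$. Set $E_\nu=0$ beyond the last nonempty block, and define recursively
$$E_\nu=(\tau_\nu+r_\nu)E_{\nu+1}+r_\nu\Omega_{\nu+1},\qquad\Omega_\nu=\bar\omega_\nu+\|\bar\omega\|_{(\Lambda)}E_\nu.$$
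We claim that, pointwise and for every $\Phi$,
$$|\Phi(\mathbf S_\nu)-\Phi_\nu|\le\|\Phi\|_{(\Lambda)}E_\nu,\qquad\omega_x(\mathbf S_\nu)\le\Omega_\nu\ll\omega_x(\mathbf S_\nu)+E_\nu.\tag{10}$$
The second statement follows from the first with $\Phi=\bar\omega$. For the first, use downward induction. We have
$$|\Phi(\mathbf S_\nu)-(\mathcal T_\nu\Phi)(\mathbf S_{\nu+1})|\le\|\Phi\|_{(\Lambda)}r_\nu\Omega_{\nu+1},$$
and the inductive hypothesis applies to $\mathcal T_\nu\Phi$. This proves (10).

Since $\omega_x(\mathbf S_{\nu+1})\le\tau_\nu\omega_x(\mathbf S_\nu)$, the recursion and (10) give $E_0\ll H\omega_x(\mathbf P)$, where
$$H=\sum_\nu\tau_\nu r_\nu\prod_{a<\nu}\tau_a(\tau_a+Cr_a).$$
The block moment bounds give
$$\|r_\nu\|_4\le(C\Lambda/\sqrt{K_\nu})^{K_\nu}\le(CA^{-1/40})^{K_\nu}.$$
By independence of the blocks, the $\nu$th term of $H$ has $L^2$ norm at most $e^{-K-\nu}$ for large $A$. Thus $\|H\|_2^*\ll e^{-K}$, and (8) gives $\mathbb EE_0\ll e^{-K}V^{-1/2}$.

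Since $K_\nu$ is even, $\Phi_0$, $E_0$ and $\Omega_0$ are polynomials of degree at most $K_\nu+2$ in each $\mathbf P_\nu$. Their length is at most
$$y^{\sum_\nu(K_\nu+2)(\nu+2)e^{-\nu}}=y^{O(K)}\le T^{O(A^{-1/4})}.$$
Part (a) follows from (10) and (3). For (b), take $\Omega=\Omega_0\ll(1+H)\omega_x(\mathbf P)$ and use (8). ∎

Apply (b) and (3) to even powers of $|P_k'(w)|$. For each fixed $q$ and large $A$, this gives
$$\mathbb E_T[Y^q\omega(u-x)]\ll_qV^{-1/2}.\tag{11}$$
Let $\mu$ be the gap between the two largest of the numbers $\Re P_k(1)$. Split $Y$ dyadically and cover the corresponding range of $u$ by unit intervals. Then (11), with exponent $q+2$, gives
$$\mathbb E_T[Y^q;\ \mu\le\lambda Y]\ll_q\lambda V^{-1/2}\qquad(\lambda\ge1).\tag{12}$$

## 5. The main term

Let $n_\delta(t)$ count the zeros of $F(\frac12+it+\delta w)$ in $\mathcal Q=(1,2]+i[0,1]$. Put $\delta_l=2^l\delta$, and let $l_*$ be the least $l\ge0$ with $\delta_l\ge\Delta$. Fubini's theorem gives
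$$N_F(\tfrac12+\delta,T)=\sum_{l<l_*}\frac T{\delta_l}\,\mathbb E_Tn_{\delta_l}+O(\log T).\tag{13}$$

Let $f_{ij}$ be the density of $U_i-U_j$ at $0$. Let $p_{ij}$ be $f_{ij}$ times the conditional probability, given $U_i=U_j$, that all other $U_k$ are smaller. Gaussian integration by parts gives
$$\mathbb E\max_kU_k=\sum_i\mathbb E[U_i;\,U_i\text{ is largest}]=\frac12\sum_{i<j}(\xi_i+\xi_j)p_{ij}.\tag{14}$$

**Proposition 8.** *Let $\delta\to0$ and $A\to\infty$ along a sequence. Suppose that, for every pair $i\ne j$ and every $\varepsilon>0$,*
$$\mathbb E_T\Big[\omega(u);\ \max_k\sup_{\mathcal K}|\ell_ke^{-P_k}-1|>\varepsilon\Big]=o(V^{-1/2}).\tag{15}$$
*Then*
$$\lim_{M\to\infty}\lim\sqrt V\,\mathbb E_T[\min(n_\delta,M);\ \mu\le M]=c_F/2.$$

*Proof.* Fix $i<j$. Write $P_i(w)-P_j(w)=u+i\vartheta+g(w)$ with $g(1)=0$, and put
$$\mathbf R=\big(\Re(P_k(1)-P_j(1))/\sqrt V\big)_{k\ne i,j}.$$
Consider first the random model. By (1), partial summation and Lindeberg's theorem, $(\Re P_k(1)/\sqrt V)_k$ and $g$ converge jointly to $(U_k)_k$ and an independent Gaussian analytic function $g_\infty$. Indeed, the covariances of $P_k(1)$ with $g(w)$ are $O(1)$, and
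$$\mathbb E\,g'(w)\overline{g'(w')}\to(\xi_i+\xi_j)\int_0^\infty se^{-s(w+\overline{w'})}ds=\frac{\xi_i+\xi_j}{(w+\overline{w'})^2}.\tag{16}$$

Take $x=0$, so that $\bar\omega$ is a function of $u$ comparable to $\omega(u)$. We claim that the image of $\sqrt V\bar\omega(u)\,\mathbb P_T$ under $(u,\vartheta\bmod2\pi,\mathbf R,g)$ converges weakly to
$$f_{ij}\,\bar\omega(u)du\ \otimes\ \frac{d\vartheta}{2\pi}\ \otimes\ \mathrm{Law}\big((U_k-U_j)_{k\ne i,j}\mid U_i=U_j\big)\ \otimes\ \mathrm{Law}(g_\infty).\tag{17}$$
By (11), $Y$ is tight under these measures. Hence so is $g$, as an analytic function on the interior of $\mathcal K$.

It remains to test against $\chi(u)e^{ir\vartheta+i\Psi}$. Here $\chi(u)=\bar\omega(u)e^{i\tau_0u}$, $r\in\mathbb Z$, and $\Psi$ is a fixed real linear form in $\mathbf R$ and finitely many values of $g$. Proposition 7(a), with a fixed $\Lambda$, lets us replace $\mathbb E_T$ by $\mathbb E$. Fourier inversion then gives
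$$\frac{\sqrt V}{2\pi}\int\hat\chi(\tau)\,\mathbb E\,e^{i(\tau u+r\vartheta+\Psi)}\,d\tau,$$
where $\hat\chi(\tau)=\int\chi(u)e^{-i\tau u}du$ is continuous and compactly supported.

The expectation is a product over primes. The small primes exceeding a suitable constant contribute centred phases bounded by $1$, of total variance at least $c(\tau^2+r^2)V-O(1)$. So the expectation is $O(e^{-c(\tau^2+r^2)V})$. For $r\ne0$ the limit is zero. For $r=0$, substitute $\tau=\tau'/\sqrt V$ and use dominated convergence. This proves (17).

Now restrict to the event that $i,j$ are the top two indices and $|u|\le M$. In the limit this event is $\{|u|\le M,\ \mathbf R<0\}$, whose boundary is null. On it, the other terms have relative size $\exp(\sqrt VR_k+O(Y))$, which tends to $0$ in measure. By (15), the function $b_j^{-1}e^{-P_j}\sum b_k\ell_k$ therefore converges in law to
$$1+(b_i/b_j)e^{u+i\vartheta+g_\infty(w)}.$$
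Almost every limit function has no zero on $\partial\mathcal Q$. By Hurwitz's theorem, the zero counts converge in law as well.

By the area formula, the integral of the limiting count against $du\,d\vartheta/2\pi$ is $\frac1{2\pi}\int_{\mathcal Q}|g_\infty'|^2$. By (16), its mean is $(\xi_i+\xi_j)/16\pi$. Multiply by $p_{ij}$, sum over pairs, and use (14). ∎

## 6. Small values of $F$, and the proof of Theorem 3

Let $\mathcal K_0=\{|w-1|\le\frac14\}$. We measure cancellation in $F$ by
$$D_\delta=\inf_{w\in\mathcal K_0}\log\frac{\sum|b_j\ell_j(w)|}{|\sum b_j\ell_j(w)|}\ge0.$$
Let $n_\delta^*$ count the zeros of $\sum b_j\ell_j$ in $|w|\le3$.

For $t\notin\mathcal B_\delta$, we have $\log|\ell_j|=\Re P_j(1)+O(Y)$ on $\mathcal K$. So, for a suitable constant $C_1$,
$$\mu>C_1Y\quad\Longrightarrow\quad n_\delta=0\ \text{ and }\ D_\delta\le1.\tag{18}$$
For the same $t$,
$$D_\delta\le C_1(Y+D_{2\delta}),\qquad n_\delta\ll Y+D_\delta,\qquad n_\delta^*\ll A+Y+D_\delta.\tag{19}$$
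To see this, divide $\sum b_j\ell_j$ by $\sup_{\mathcal K}\sum|b_j\ell_j|$. The first bound is the two-constants theorem, which carries smallness from $2\mathcal K_0$ to $\mathcal K_0$. The second is Jensen's inequality in $\mathcal K$. The third is Jensen's inequality in $|w|\le10$, with Lemma 5(b).

**Lemma 9.** *For each fixed $q$ and $1\le R\le\min(A,2\Delta/\delta)$,*
$$\mathbb P_T(t\notin\mathcal B_\delta,\ D_\delta>1+\log R)\ll_qR^{-q}V^{-1/2}.$$

*Proof.* By (18) and (12), we may assume that $R$ is large. Put $\Lambda=R^{1/12}$. By the same two statements, we may discard the event $Y>\Lambda$.

Choose $w_1,\dots,w_m\in\mathcal K_0$. With the convention $x_{Jk}=0$, let
$$\mathcal S(\epsilon)=\Big\{(x_{jk})\in\mathbb C^{(J-1)m}:\Big|\sum_jb_je^{x_{jk}}\Big|\le\epsilon\sum_j|b_je^{x_{jk}}|\ \text{ for all }k\Big\}.$$
On the remaining event, Lemma 5(a) gives $\mathbf P\in\mathcal S(C/\Lambda)$. Also $\omega(u)\gg\Lambda^{-2}$ for some pair of indices.

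Choose $C'$ so that $\mathcal S=\mathcal S(C'/\Lambda)$ contains the $1/\Lambda$-neighbourhood of $\mathcal S(C/\Lambda)$. Then $\Phi=(\omega_0\mathbf 1_{\mathcal S})*\psi_\Lambda$ satisfies $\Phi(\mathbf P)\gg\Lambda^{-2}$ on our event. By (9) and Proposition 7(a), it suffices to prove $\mathbb E\Phi(\mathbf P)\ll\Lambda^{-m}V^{-1/2}$ and then take $m$ large.

The set $\mathcal S$ has volume $O(\Lambda^{-2m})$ in every unit cube. Indeed, for each $k$, at least two terms are comparable to the sum of the absolute values. One of them has $j<J$. Given the other coordinates, that $x_{jk}$ is determined modulo $2\pi i$ up to $O(1/\Lambda)$.

Let $\mathbf Z$ be the contribution to $\mathbf P$ of the primes with $1\le\delta\log p\le2$, plus an independent vector of density $\psi_\Lambda$. All its moments are bounded. By (1), the covariance of the prime part tends to a nondegenerate limit as $\delta\to0$. This uses the linear independence of the functions $e^{-w_ks}$ on $[1,2]$, and $\xi_j>0$ for $j<J$.

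The characteristic function of $\mathbf Z$ vanishes for $|\zeta|>\Lambda$. Each of these primes contributes $O(e^{-1/2\delta})=o(1/\Lambda)$. So the characteristic function is $O(e^{-c|\zeta|^2})$, and $\mathbf Z$ has bounded density. Splitting at $|\mathbf Z|=\Lambda^{1/2J}$ gives
$$\sup_{\mathbf p}\mathbb E[(1+|\mathbf Z|^2)\mathbf 1_{\mathcal S}(\mathbf p+\mathbf Z)]\ll\Lambda^{-m}.$$
Let $\mathbf P'$ be the contribution of the other primes, which include all small primes. Then $\mathbb E\Phi(\mathbf P)\ll\Lambda^{-m}\,\mathbb E\omega_0(\mathbf P')\ll\Lambda^{-m}V^{-1/2}$. ∎

Put $\mathcal B^*_\delta=\bigcup_{l\le l_*}\mathcal B_{\delta_l}$. The last set in this union is empty, since $\Delta\ge2$.

**Lemma 10.** *For some $c_0>0$,*
$$\mathbb E_T\big[D_\delta^2\mathbf 1_{D_\delta>1}+n_\delta^2;\ t\notin\mathcal B_\delta^*\big]\ll V^{-1/2},\qquad\mathbb E_T[1+n_\delta;\ \mathcal B_\delta^*]\ll e^{-c_0A}.$$

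*Proof.* Use the subscript $l$ for quantities at scale $\delta_l$. The choice of $\Delta$ gives $D_{l_*}\ll1$, so we may assume $l_*\ge1$.

Let $\mathcal E_l$ be the event that $t\notin\mathcal B_\delta^*$ and $D_i>i+1$ for all $i\le l$. On $\mathcal E_0$, iterate the first bound in (19) until the first $k$ with $D_k\le k+1$ or $k=l_*$. This gives
$$D_0\ll\sum_{l<l_*}(2C_1)^l\,Y_l\,\mathbf 1_{\mathcal E_l}.$$
Apply Lemma 9 at scale $i=\lfloor l/2\rfloor$ with $R=2^i$. Since $V\le(l+1)V_l$, we obtain $\mathbb P_T(\mathcal E_l)\ll_q2^{-ql}V^{-1/2}$ for every $q$. By (18) and (12), we also have $\mathbb E_T[Y_l^4;\mathcal E_l]\ll(l+1)V^{-1/2}$.

Take $q$ large. The Cauchy–Schwarz and Minkowski inequalities then prove the bound for $D_\delta$. The bound for $n_\delta^2$ follows from (18), (19) and (12).

If $t\in\mathcal B_\delta^*$, then $t\in\mathcal B_{\delta_{l-1}}\setminus\mathcal B^*_{\delta_l}$ for some $l\ge1$. In that case $n_\delta\le n^*_{\delta_l}\ll2^lA+Y_l+D_l$. By Cauchy–Schwarz, the second expectation is $\ll\sum_l2^lA\,e^{-c2^lA}$. ∎

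*Proof of Theorem 3.* Suppose first that GRH holds or that $\sqrt V\le e^{c_0A/2}$. Then $\mathcal B_\delta^*$ contributes $o(V^{-1/2})$, and (15) follows from Lemma 5(a) and (11).

Outside $\mathcal B^*_\delta$, (18) gives
$$0\le n_\delta-\min(n_\delta,M)\mathbf 1_{\mu\le M}\ll M^{-1}\big(n_\delta^2+Y^2\mathbf 1_{\mu\le C_1Y}\big).$$
Proposition 8, Lemma 10 and (12) now show that $\sqrt V\,\mathbb E_Tn_{\delta_l}\to c_F/2$ for each fixed $l$. These quantities are $O(\sqrt{l+1})$ uniformly. Dominated convergence in (13) gives $N_F\sim c_FT/(\delta\sqrt V)$.

If instead $\sqrt V>e^{c_0A/2}$, then Lemma 10 and (13) bound both $N_F$ and the main term by $O(\delta^{-1}Te^{-c_0A/2})$. This is within the stated error.

For the last assertion, assume GRH and fix a large $A\ge a$. By Lemma 5(b), the box $[a/A,1]+i[0,1]$ contains no zero of $\sum b_j\ell_j$ unless $\mu\le\lambda Y$, for some $\lambda=\lambda(a,A)$. It contains at most $n_\delta^*$ zeros in any case. By (19), (12) and Lemma 10, the mean count is $O_a(V^{-1/2})$. With (13), this proves the upper bound. The lower bound follows from Theorem 2, proved next. ∎

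## 7. Proof of Theorem 2

For bounded $A$, the set $\mathcal B_\delta$ could a priori contain every tie. We prove (15) directly, using a mollifier as in [RS1], but under the weight $\Omega$.

Let $L(s)=\sum\lambda(n)n^{-s}$ be one of the factors of some $L_k$, of degree $d\in\{1,2\}$. Let $L(\alpha;X)$ be its Euler product with $p^{-s}$ replaced by $X_pp^{-1/2-\alpha}$. Let $L_y(\alpha;X)$ be the part with $p\le y$.

The series $\mathcal R(s)=\sum|\lambda(n)|^2n^{-s}$ continues to $\Re s\ge\frac34$ with polynomial growth. Its only pole there is a simple pole at $1$. Let $\mathcal R_y$ be $\mathcal R$ with the Euler factors at $p\le y$ removed. For a polynomial $f$ in the primes up to $y$, put
$$Z_f(\alpha)=\mathbb E[|L_y(\alpha;X)|^2f]\;\mathcal R_y(1+2\alpha).$$
For $\alpha>0$, this equals $\mathbb E[|L(\alpha;X)|^2f]$.

Let $\langle\cdot\rangle$ denote the normalised average over $t$ with weight $\varphi(t/T)$. Here $\varphi\in C_c^\infty(0,\infty)$ is fixed, nonnegative, and equal to $1$ on $[\frac12,3]$.

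**Lemma 11.** *There is $\theta>0$ such that, for $f$ of length at most $T^\theta$ and $0<\alpha\asymp1/\log T$,*
$$\langle L(\tfrac12+\alpha+it)f\rangle=\mathbb E[L(\alpha;X)f]+O(T^{-\theta}\|f\|_1),$$
$$\langle|L(\tfrac12+\alpha+it)|^2f\rangle=Z_f(\alpha)+\mathfrak x\,Z_f(-\alpha)+O(T^{-\theta}\|f\|_1),$$
*where $|\mathfrak x|\le2T^{-2\alpha}$ for large $T$.*

*Proof.* This is the standard twisted moment computation; compare [Y] and [AT, §3]. It suffices to treat $f=(h/k)^{-it}$ with $(h,k)=1$, with an error $O((hk)^CT^{-c})$.

For the first formula, use $L(s)=\sum\lambda(n)n^{-s}e^{-n/T^{10}}+O(1/T)$. If $hn\ne k$, then $|\log(hn/k)|\ge1/2k$, and integration by parts makes the term negligible.

For the second, the approximate functional equation gives
$$|L(\tfrac12+\alpha+it)|^2=\sum_\pm\mathfrak x_\pm(t)\sum_{m,n}\frac{\lambda(m)\overline{\lambda(n)}}{(mn)^{1/2\pm\alpha}}\Big(\frac mn\Big)^{-it}\frac1{2\pi i}\int_{(1)}\frac{e^{s^2}(1-s^2/\alpha^2)\,g_\pm(s,t)}{(mn)^s}\frac{ds}s+O(T^{-1}).$$
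Here $\mathfrak x_+=1$ and $\mathfrak x_-\sim T^{-2d\alpha}$. The $g_\pm$ are ratios of gamma factors, with $g_\pm(0,t)=1$ and $g_\pm\ll T^{d\Re s}e^{C|s|}$.

The terms with $hm=kn$ give the Dirichlet series $Z_f(\pm\alpha+s)$. Its pole is cancelled by $1-s^2/\alpha^2$. Moving the contour to $\Re s=-\frac1{10}$ gives the two main terms with an acceptable error.

The other terms are negligible unless $mn\le T^{d+\varepsilon}$ and $0<|hm-kn|\le T^{\varepsilon-1}hm$. For $d=1$ there are no such terms.

For $d=2$, split smoothly into ranges $hm\asymp kn\asymp N$, where $T^{1-\varepsilon}\ll N\ll T^{1+\varepsilon}\sqrt{hk}$. We use Harcos's bound [Hc, Theorem 1], valid for every level and nebentypus. For $r\ne0$, and $W$ supported in $[N,2N]^2$ with $W^{(a,b)}\ll(T^\varepsilon/N)^{a+b}$, it gives
$$\sum_{hm-kn=r}\lambda(m)\overline{\lambda(n)}W(hm,kn)\ll N^{9/10}T^{O(\varepsilon)}.$$
The factor $(1+r/kn)^{-it}$ satisfies these derivative bounds. Summing over $|r|\ll NT^{\varepsilon-1}$ bounds the off-diagonal contribution by $(hk)^CT^{-1/10+O(\varepsilon)}$. ∎

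Fix a large $A$, take $B=\sqrt{\log A}$, and let $T\to\infty$. Define $\ell$ and $P=\sum P_\nu$ for the factor $L$ as in Section 2. With $K_\nu$ as in Section 4, put
$$\mathcal M(w)=\prod_\nu\sum_{k<K_\nu}\frac{(-P_\nu(w))^k}{k!}.$$
This polynomial has length $T^{O(A^{-1/4})}$. Moreover,
$$e^P\mathcal M=\prod_\nu(1+\epsilon_\nu),\qquad|\epsilon_\nu|\le e^{|P_\nu|}|P_\nu|^{K_\nu}/K_\nu!.\tag{20}$$
The block moments give $\|\epsilon_\nu\|_8\le e^{-K_\nu}$. Writing the product minus $1$ as $\sum_\nu\epsilon_\nu\prod_{a<\nu}(1+\epsilon_a)$, we get $\|e^P\mathcal M-1\|_8^*\ll e^{-K}$.

We claim that, uniformly for $w\in\mathcal K'$,
$$\limsup_{T\to\infty}\sqrt V\,\mathbb E_T\big[\omega(u)|\ell(w)\mathcal M(w)-1|^2\big]\ll e^{-cB}+e^{-A/2}\exp(e^{CB}).\tag{21}$$
The right side tends to $0$ as $A\to\infty$.

To prove (21), replace $\omega(u)$ by $\Omega$. Shifting $t$ rotates each $X_p$, which preserves the length and norm bounds for $\Omega$. We may therefore take $w$ real and put $\alpha=\delta w$. Majorise by the smooth average, expand the square and apply Lemma 11. The polynomials involved have $L^1$ norm $(\log T)^{O(1)}$, so the errors are negligible.

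We have $\mathcal R_y(1+2\alpha)\ll1$, because $\alpha\log y\gg1$. Also $|\mathcal R(1-2\alpha)|\ll\mathcal R(1+2\alpha)$, and each removed Euler factor is at least as large at $1-2\alpha$ as at $1+2\alpha$. Hence $|\mathcal R_y(1-2\alpha)|\ll1$. By Proposition 7(b), the quantity in (21) is
$$\ll\big(\|L(\alpha;X)\mathcal M-1\|_4^*\big)^2+e^{-A/2}\big(\|L_y(-\alpha;X)\mathcal M\|_4^*\big)^2+o(1).\tag{22}$$

Put $\Xi^+=\log L(\alpha;X)-P$ and $\Xi^-=\log L_y(-\alpha;X)-P$. Each is a sum of independent centred terms $\Xi_p^\pm$. The term $\Xi_p^+$ has three forms:

* for small $p$, it consists of the omitted prime powers;
* for the other $p\le\sqrt y$, it is $O(1/p)$;
* for $p>\sqrt y$, it is $O(p^{-1/2-\alpha})$.

For $p\le y$ we have $\Xi_p^-=\Xi_p^++O(\alpha p^{\alpha-1/2}\log p)$. Thus $\sum\|\Xi^\pm_p\|_\infty^2$ is $O(\delta^{1/3})$ over the small primes. Over the other primes it is $O(e^{-cB}+\delta)$ for the plus sign and $O(e^{CB})$ for the minus sign.

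A sum $\Xi$ with $\sum\|\Xi_p\|_\infty^2=\varsigma^2$ satisfies $\|e^\Xi-1\|_8\ll\varsigma e^{C\varsigma^2}$, by Hoeffding's inequality. Therefore
$$\|e^{\Xi^+}-1\|_8^*\ll e^{-cB}+o(1),\qquad\|e^{\Xi^-}\|_8^*\ll\exp(e^{CB}).$$
Together with (22) and the bound for $e^P\mathcal M-1$, this proves (21). Integrating over $\mathcal K'$ gives the same bound for $\sup_{\mathcal K}|\ell\mathcal M-1|^2$.

By (20), $e^P\mathcal M=1+O(e^{-K})$ on $\mathcal K$, unless $\sup_{\mathcal K}|P_\nu|>K_\nu/10$ for some $\nu$. Apply Proposition 7(b) and (3) to $|P_\nu|^4$. The $\omega(u)$-weighted probability of this exception is
$$\ll V^{-1/2}\sum_\nu(\nu+1)K_\nu^{-4}\ll V^{-1/2}K^{-2}.$$
Multiply over the factors of each $L_k$. We conclude that (15) holds whenever $A\to\infty$ and $T$ is sufficiently large in terms of $A$.

If Theorem 2 failed for some $\varepsilon$, it would fail for some $A_n\to\infty$, with $T_n$ as large as we please. Choose $T_n$ so that $V\sim\log\log T_n$ and (15) holds at each scale $\delta_l$ with $l$ fixed. Proposition 8 gives $\liminf\sqrt V\,\mathbb E_Tn_{\delta_l}\ge c_F/2$ for every $l$. Inserting this in (13) gives a contradiction. ∎

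## 8. Proof of Theorem 4

The notation of this section is independent of the preceding sections, apart from $p_{ij}$, which we use with all $\xi_j=1$.

**The model.** Let $\alpha_k$ be independent and rotation invariant, with $|\alpha_k|^2\sim\mathrm{Beta}(1,k+1)$. Put
$$\Phi_0^*=1,\qquad\Phi_{k+1}^*=\Phi_k^*-\alpha_kz\Phi_k,\qquad\Phi_k(z)=z^k\overline{\Phi_k^*(1/\bar z)}.$$
The polynomial $\Phi_k^*$ has no zero in the closed unit disc, and its law is invariant under rotations of $z$.

By Killip and Nenciu [KN] (see [LN, (13)]), the characteristic polynomial of a Haar unitary matrix has the law of $\Phi_{N-1}^*-\eta z\Phi_{N-1}$. Here $\eta$ is independent and uniform on the circle, and $(-1)^{N+1}\eta$ is the determinant. The rotation $z\mapsto\lambda z$ changes $\eta$ to $\lambda^N\eta$ in law. So $SU(N)$ corresponds to a fixed value of $\eta$, and the law of $N_{\rm on}$ does not depend on that value. We may therefore use one uniform $\eta$, common to all $J$ polynomials.

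The variables $a_k=\alpha_k\Phi_k(1)/\Phi_k^*(1)$ have the same joint law as the $\alpha_k$. Put $D_k=(\log\Phi_k^*)'(1)$ and $\psi_k=k+1-2\Re D_k$. The recursion gives
$$D_{k+1}=D_k-\frac{a_k\psi_k}{1-a_k},\qquad\psi_{k+1}=1+\Pi_k\psi_k,\qquad\Pi_k=\Re\frac{1+a_k}{1-a_k}.\tag{23}$$
Let
$$S=\log\Phi_{N-1}^*(1)=\sum_{k\le N-2}\log(1-a_k),\qquad Q=1-2D_{N-1}/N,$$
so that $\Re Q=\psi_{N-1}/N$.

The variable $(1+a_k)/(1-a_k)=x+iy$ has density proportional to $x^k((1+x)^2+y^2)^{-k-2}$. Hence $\Pi_k\overset d=\Gamma_{k+1}/\Gamma_{k+2}$, a ratio of independent gamma variables. Induction in (23), using the beta–gamma identity, gives $\psi_k\overset d=1+\Gamma_k/\Gamma_2$. Thus $1/\psi_{N-1}\sim\mathrm{Beta}(2,N-1)$, and
$$\mathbb E[\Re Q\log\Re Q]=\sum_{k=1}^{N-1}\frac1k-\log N\to\gamma_E.\tag{24}$$

The function $1-2z(\log\Phi_{N-1}^*)'(z)/N$ is analytic with positive real part on the closed disc, and equals $1$ at the origin. Rotation invariance, the mean value property and M. Riesz's conjugate function theorem give
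$$\mathbb EQ=1,\qquad\mathbb Ee^{-vQ}=e^{-v}\quad(v>0),\qquad\|Q\|_{3/2}\ll1.\tag{25}$$

**An exact formula.** Attach the index $j$ to the $J$ independent copies, and put $\pi_j=b_je^{S_j}/\sum_ib_ie^{S_i}$.

Since $a_0$ is uniform on the disc, $\mathbb P(|1+c(1-a_0)|<\epsilon)\ll\epsilon^2$, uniformly in $c\in\mathbb C$. So $|\pi_i|^{5/3}$ has bounded mean, even conditionally on everything except the coefficient $a_0$ of the $i$th copy. Since $|\pi_j|\le1+\sum_{i\ne j}|\pi_i|$, we get
$$\mathbb E|\pi_jW|\ll\mathbb E|W|\quad\text{if }W\text{ depends only on the }j\text{th copy}.\tag{26}$$

Let $G=\sum b_j\Phi_{N-1,j}^*$. By (26) and rotation invariance, $G'/G$ is almost surely integrable on the circle, so $G$ has no zeros there. The zeros counted by $N_{\rm on}$ are the solutions of $z^N\overline{G(z)}/G(z)=\bar\eta$. Averaging over $\eta$ gives the total variation of the argument of the left side, divided by $2\pi$. By rotation invariance,
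$$\mathbb EN_{\rm on}=\mathbb E\Big|N-2\Re\frac{G'(1)}{G(1)}\Big|=N\,\mathbb E\Big|\Re\sum_j\pi_jQ_j\Big|.\tag{27}$$

**Decoupling.** Let $m=\lfloor N/\log^3N\rfloor$. Split $S=S'+S''$ according as $k<m$ or $k\ge m$. Then $V:=\mathbb E|S'|^2\sim\log N$. The Marcinkiewicz–Zygmund inequality gives $\|S'\|_q\ll_q\sqrt V$ and $\|S''\|_q\ll_q\sqrt{\log V}$.

Let $\tilde Q$ be $Q$ computed after resampling $a_0,\dots,a_{m-1}$. By (23), $D_{N-1}$ depends on those coefficients only through $D_m-\psi_mR$, where
$$R=\sum_{k=m}^{N-2}\frac{a_k}{1-a_k}\prod_{l=m}^{k-1}\Pi_l.$$
We have $\mathbb E\Pi_l=1$, $\mathbb E\Pi_l^2=1+2/l$ and $\mathbb E|a_k/(1-a_k)|^2=1/k$. In each dyadic range of $k$, factor out the product of the earlier $\Pi_l$. What remains is an independent sum of orthogonal terms, bounded in $L^2$. Hence $\mathbb E|R|\ll\log N$. Since $\mathbb E|D_m|+\mathbb E\psi_m\ll m$ by (25), we obtain $\mathbb E|Q-\tilde Q|\ll V^{-2}$.

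In the covariance of $\Re S''$ with $\Re\tilde Q$, only the diagonal terms from (23) survive. Therefore
$$\mathbb E[\Re S''\,\Re\tilde Q]=\frac1N\sum_{k=m}^{N-2}(k+1)\,\mathbb E\log(1-|a_k|^2)=-\frac{N-1-m}N\to-1.\tag{28}$$

Put $s_j=S_j''+\log b_j$. For $\mathbf x\in\mathbb C^J$, let $j(\mathbf x)$ maximise $\Re x_j$, and define
$$H(\mathbf x)=\Re\tilde Q_{j(\mathbf x)}-\bigg|\Re\frac{\sum_je^{x_j+s_j}\tilde Q_j}{\sum_je^{x_j+s_j}}\bigg|.$$
The vector $\mathbf S'$ is independent of $(\mathbf s,\tilde{\mathbf Q})$. So (25)–(27) give
$$1-\mathbb EN_{\rm on}/N=\mathbb EH(\mathbf S')+O(V^{-2}).\tag{29}$$

**Reduction to two terms.** Near $0$, the characteristic function of $S'$ is $\exp(-V|\xi|^2/4+O(|\xi|^3))$. By the estimates in [BHNN, §3.4], it is at most $e^{-cV|\xi|^2}$ for $|\xi|^2\le32m$, and it is $O(|\xi|^{-3})$ beyond that range.

Fourier inversion shows that the density of $S'$ is within $O(V^{-5/2})$ of the centred complex Gaussian density of variance $V$. Splitting at radius $V^{11/20}$ bounds the total variation distance by $O(V^{-7/5})$.

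Condition on $(\mathbf s,\tilde{\mathbf Q})$. Under either law, the $L^{5/3}$ norm of $H$ is $O(|\tilde{\mathbf Q}|)$. By Hölder's inequality, replacing $\mathbf S'$ by a Gaussian vector $\mathbf x$ costs $O(|\tilde{\mathbf Q}|V^{-14/25})$.

Put $h=V^{1/10}$. The event $\max|s_j|>h$ contributes negligibly, by the moments of $S''$ and (25). Let $H_2$ be $H$ computed using only the two indices with largest $\Re x_j$. Then $|H-H_2|\ll V^2e^{-h}|\tilde{\mathbf Q}|$, unless three of the $\Re x_j$ lie within $3h$ of each other or a two-term weight exceeds $V$.

These exceptions have probability $O(h^2/V)$. Each $x_j$ has density $O(V^{-1/2})$ modulo $2\pi i$, so each weight exceeds $u\ge3$ with probability $O(u^{-2}V^{-1/2})$. The exceptions therefore contribute
$$\ll|\tilde{\mathbf Q}|(h^3V^{-1}+h^{-1}V^{-1/2})\ll|\tilde{\mathbf Q}|V^{-3/5}.$$

On the event that $i,j$ are the top indices, $\Re(x_i-x_j)$ has density $p_{ij}V^{-1/2}+O(|x|/V)$ at $x$. The imaginary part is independent, and its density modulo $2\pi$ is uniform up to $O(e^{-cV})$. Let $H_{12}(x+i\vartheta)$ be the two-term function for the indices $1,2$, at $x_1-x_2=x+i\vartheta$. The integral of $(1+|x|)|H_{12}|$ is $O(h^2|\tilde{\mathbf Q}|)$. So this pair contributes to (29)
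$$\frac{p_{12}}{\sqrt V}\ \mathbb E\int_{\mathbb R}\int_0^{2\pi}H_{12}\,\frac{d\vartheta}{2\pi}\,dx+o(V^{-1/2}).\tag{30}$$

**The constant.** Put $\tau=x+i\vartheta+s_1-s_2$ and $\chi=(e^\tau\tilde Q_1+\tilde Q_2)/(e^\tau+1)$. The $\vartheta$-average of $\chi$ is $\tilde Q_1$ for $\Re\tau>0$ and $\tilde Q_2$ for $\Re\tau<0$. Since $|\Re\chi|=\Re\chi+2(\Re\chi)_-$, the double integral in (30) equals
$$-\Re(s_1-s_2)\,\Re(\tilde Q_1-\tilde Q_2)-2I,\qquad I=\iint(\Re\chi)_-\,\frac{d\vartheta}{2\pi}\,dx.$$
By (28), the mean of the first term tends to $2$.

To evaluate $I$, change variables from $\tau$ to $\chi$. For $\Re\chi<0$,
$$\frac{d\tau}{d\chi}=\int_0^\infty(e^{-v\tilde Q_1}-e^{-v\tilde Q_2})\,e^{v\chi}\,dv.$$
Plancherel's theorem on vertical lines gives
$$I=\frac14\int_0^\infty|e^{-v\tilde Q_1}-e^{-v\tilde Q_2}|^2\frac{dv}{v^2}.$$
By independence, (25) and (24),
$$\mathbb EI=\int_0^\infty\big(\mathbb Ee^{-v\Re Q}-e^{-v}\big)\frac{dv}{v^2}=\mathbb E[\Re Q\log\Re Q]\to\gamma_E.$$
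Thus each pair contributes $(2-2\gamma_E+o(1))p_{ij}/\sqrt V$. By (14), $\sum_{i<j}p_{ij}=m_J/\sqrt2$. This proves Theorem 4. ∎
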